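\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm d}

\title{On the generation and exact control of water waves\\ by a vibrating patch of the bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the full equations of periodic gravity water waves, without surface tension, in two and three space dimensions. The control is a wave maker: a piece of the impermeable bottom, as small as we please, whose shape is prescribed as a function of time. To our knowledge, controllability by such a device has been studied only for linearized or long-wave models.

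First, we prove that a smooth motion of the wave maker, of arbitrarily small amplitude, makes the wave issued from any analytic state follow as closely as desired any prescribed evolution of the free surface and of the potential on it. Only the volume has to be respected. The waves may be large and overhanging, and the time may be short.

Second, we obtain global exact controllability. Any two isotopic states of class $C^3$ with the same volume are joined, in any given time, by a solution that is analytic in space at intermediate times. The motion of the bottom is then continuous, and it is smooth except at the two end times.

The proof is based on the \emph{Moonwalking} found by Chambrion and Munnier for swimmers in a perfect fluid: small and fast shape-changes have a second order effect that can be chosen freely. On the free surface this effect replaces an external pressure. On the bottom it replaces sources and sinks.
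\end{abstract}

\noindent{\bf Keywords:} Water waves, wave maker, perfect fluid, global controllability, tracking, Lie brackets.

\noindent{\bf AMS Subject Classification:} 76B15, 76B75, 93B05, 35R35, 35A10.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{History}

A wave maker is a piece of solid boundary that is set in motion in order to create waves or to absorb them. Which waves can be obtained in this way? The question arises in the design of laboratory tanks and in the study of waves raised by the sea floor. In mathematical terms, it is the controllability problem for the free boundary Euler equations, with the shape of the solid boundary as the control.

The available answers concern simplified models. The equations linearized at rest were studied by Reid and Russell \cite{RR}, Mottelet \cite{Mo}, and Su, Tucsnak and Weiss \cite{STW}. Fontelos and L\'opez-R\'\i os \cite{FL} considered linear waves controlled by injection of fluid through the wall. Coron \cite{Co2} proved the local controllability of a moving tank described by the shallow water equations. Nersisyan, Dutykh and Zuazua \cite{NDZ} optimized numerically, in a model of BBM type, the shape and the trajectory of an object sliding on the bottom.

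For the full nonlinear equations, the known results use another actuator, namely a pressure applied to a part of the free surface. Alazard, Baldi and Han-Kwan \cite{ABH} proved that small two-dimensional gravity-capillary waves are exactly controllable in any time. This was extended to three dimensions by Zhu \cite{Zh}, to uneven bottoms and constant vorticity by Haus and Pasquali \cite{HP}, and to hydroelastic waves by Wan and Yang \cite{WY}. For stabilization, see \cite{Al,DZ}. These controllability theorems are local. They use the fact that surface tension, or elasticity, makes short waves travel arbitrarily fast. Pure gravity waves do not have this property. Moreover, a wave maker lying on the bottom acts on the surface only through a smoothing operator. We know of no controllability result, even local or approximate, for the full equations with a wave maker.

Our starting point is the work of Chambrion and Munnier \cite{CM} on a shape-changing body in a potential flow. They show that the potential depends analytically on the shape. They then prove, by means of Lie brackets, that the body can follow any trajectory while its shape stays arbitrarily close to any prescribed one. They call this Moonwalking. We apply this idea to the two boundaries of a layer of water.

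Several other ideas are borrowed. Prescribing the free surface and continuing the potential away from it goes back to John \cite{Jo}. In the control of perfect fluids, it is now standard to build a potential flow near the object of interest and to approximate it by a Runge argument: see Coron \cite{Co1}, Glass and Horsin \cite{GH}, and recently \cite{AHY}. The mass transport due to a travelling wave is the Stokes drift, and propulsion in a perfect fluid by small deformations was analysed by Saffman \cite{Sa}. Analytic water waves were constructed by Kano and Nishida \cite{KN}. Our analytic estimates use the translation trick of Angenent \cite{An} and the iteration of Nishida \cite{Ni}.

\subsection{Main results}

The state of the fluid consists of the free surface and of the trace of the potential on it. The bottom may move only over a given open set $\omega$, and no fluid crosses it. We address two problems.
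\begin{itemize}
\item {\bf Tracking:} can the wave maker force the state to stay close to a prescribed path?
\item {\bf Exact controllability:} can it bring the fluid from one prescribed state to another?
\end{itemize}
Theorem~\ref{th:track} solves the first problem for every continuous path of constant volume that starts from an analytic state, for instance from rest. The displacement of the bottom is smooth and arbitrarily small. No restriction is placed on the size of the waves, on the time or on $\omega$.

Theorem~\ref{th:fine} removes the analyticity assumption and allows the error to tend to zero at the ends of the time interval. It yields Corollary~\ref{cor:exact}, which solves the second problem for arbitrary states of finite regularity. There the bottom is allowed to vibrate faster and faster near the end times.

Three facts are combined. Proposition~\ref{pr:surface} states that every path of states is close to an exact free surface flow, provided that we define the potential only near the surface. Propositions~\ref{pr:runge} and~\ref{pr:bottom} state that a small vibration of the bottom reproduces such a local potential with any accuracy. Proposition~\ref{pr:stab} states that this is enough: local flows are stable in analytic norms on the whole time interval, with constants that do not depend on the speed of the bottom.

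\subsection{Outline of the paper}

The model is described in Section~\ref{sec:setting}. Section~\ref{sec:pot} deals with the dependence of the potential on the shape and with the stability of local flows. The controllability results are stated and discussed in Subsection~\ref{sec:main}, and proved in the rest of Section~\ref{sec:control}. Appendix~\ref{app:classical} recalls two classical facts, and Appendix~\ref{app:CK} contains the Cauchy--Kovalevskaya lemma that we need.

\section{Setting of the problem}\label{sec:setting}

\subsection{Notation}

Let $d\ge1$, the physical cases being $d=1,2$, and let $\T^d=(\R/2\pi\mathbf Z)^d$. Points of the cylinder $\T^d\times\R$ are written $y=(x,z)$. The horizontal and vertical unit vectors are $\mathbf e_1,\dots,\mathbf e_d$ and $\mathbf e_z$. We fix an integer $m\ge3$, the gravity $g\in\R$, a bottom profile $b\in C^\infty(\T^d)$ and a nonempty open set $\omega\subset\T^d$. Shrinking $\omega$, we assume that it is a small ball.

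The norm of the H\"older space $C^{k,1/2}(\T^d)$ is denoted by $|\cdot|_k$. For $0<\sigma\le1$, let $A^k_\sigma$ be the space of real functions on $\T^d$ that extend holomorphically to $|\operatorname{Im}\alpha|<\sigma$ with
$$\|f\|_{\sigma,k}:=\sup_{|v|<\sigma}|f(\cdot+iv)|_k<\infty .$$
We use the same notation for vector-valued functions. These spaces are algebras, and Cauchy's formula gives
\begin{equation}\label{cauchy}
\|f\|_{\sigma,2}\le \frac{C}{\sigma'-\sigma}\|f\|_{\sigma',1},\qquad(0<\sigma<\sigma'\le1).
\end{equation}

\subsection{Kinematics}

\begin{defn}
A \emph{surface} is a $C^m$ embedding $X=(X_h,X_z):\T^d\to\{z>b(x)\}$ of the form $X(\alpha)=(\alpha,0)+\tilde X(\alpha)$, where $\tilde X:\T^d\to\R^{d+1}$. A \emph{state} is a pair $(X,\psi)$, where $X$ is a surface and $\psi\in C^m(\T^d)$. It is \emph{analytic} if $X$ and $\psi$ are real analytic.
\end{defn}

Surfaces form an open subset of an affine space. Graphs $X(\alpha)=(\alpha,\eta(\alpha))$ with $\eta>b$ are examples, but a surface may overhang. Since $X_h$ has degree one, the image of $X$ splits the cylinder into a lower and an upper connected component. We denote by $n$ the unit normal pointing into the upper one.

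The bottom is $\{z=b(x)+\beta(x)\}$, where the displacement $\beta$ is the control. When the bottom lies below $X$, the fluid occupies the domain $\mathcal F(X,\beta)$ between them. We set
$$\Vol(X):=|\mathcal F(X,0)|=\int_{\T^d}X_z\det\nabla X_h\dd\alpha-\int_{\T^d}b\dd x .$$
Thus $\Vol(X+c\,\mathbf e_z)=\Vol(X)+(2\pi)^dc$, and $\frac{\mathrm d}{\mathrm dt}\Vol(X)=\int\partial_tX\cdot n\dd S$ for a moving surface.

Neither the parametrization of the surface nor an additive constant in $\psi$ has a physical meaning. We therefore put $\|(X,\psi)\|_m:=\|X\|_{C^m}+\|\nabla\psi\|_{C^{m-1}}$ and measure the deviation of a state $(\gamma,\psi)$ from a target by
$$\mathrm d_m\big((\gamma,\psi),(X^\dagger,\psi^\dagger)\big):=\inf_\kappa\|(\gamma\circ\kappa-X^\dagger,\ \psi\circ\kappa-\psi^\dagger)\|_m .$$
Here $\kappa$ runs over the analytic diffeomorphisms of $\T^d$ homotopic to the identity.

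\subsection{Equations of motion}

Let $\gamma(t,\alpha)$ be the position of the surface particle with label $\alpha$, and let $\psi(t,\alpha)$ be the value of the potential there. Set
$$N_\beta\varphi:=\big(\partial_z\varphi-\nabla(b+\beta)\cdot\nabla_x\varphi\big)\big|_{z=b+\beta}.$$
The potential $\varphi$ solves
\begin{equation}\label{laplace}
\Delta\varphi=0\ \text{ in }\mathcal F(\gamma,\beta),\qquad \varphi\circ\gamma=\psi,\qquad N_\beta\varphi=\partial_t\beta .
\end{equation}
The last condition says that the bottom is impermeable. The water wave equations are
\begin{equation}\label{ww}
\partial_t\gamma=\nabla\varphi\circ\gamma,\qquad \partial_t\psi=\tfrac12|\nabla\varphi\circ\gamma|^2-g\gamma_z .
\end{equation}
Given the first equation, the second one says that the pressure $-(\partial_t\varphi+\frac12|\nabla\varphi|^2+gz)$ vanishes on the surface. When the surface is a graph $z=\eta(t,x)$ and $\psi$ is written as a function of $x$, this is the Zakharov--Craig--Sulem system over a moving bottom \cite{La}.

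\begin{defn}
Let $\beta$ be smooth on $I\times\T^d$, where $I$ is an interval. A \emph{solution} on $I$ is a path of states $(\gamma,\psi)$ lying above the moving bottom and satisfying \eqref{laplace}--\eqref{ww}, such that, locally in time, $(\tilde\gamma,\psi)$ is of class $C^1$ with values in $A^2_\sigma$ for some $\sigma>0$.
\end{defn}

Along a solution, $\Vol(\gamma)-\int\beta\dd x$ is constant. The system is invariant under a change of labels that does not depend on time. It is also invariant under the time reversal $(\gamma,\psi,\beta)(t)\mapsto(\gamma,-\psi,\beta)(-t)$.

\section{Potentials and local flows}\label{sec:pot}

\subsection{Dependence of the potential on the shape}

\begin{lemma}\label{le:holo}
Let $X_*$ be a smooth surface and $K$ a compact subset of $\mathcal F_*:=\mathcal F(X_*,0)$. For $(X,\beta)$ near $(X_*,0)$ in $C^{2,1/2}$, let $\varphi$ solve
\begin{equation}\label{bvp}
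\Delta\varphi=0\ \text{ in }\mathcal F(X,\beta),\qquad\varphi\circ X=\theta,\qquad N_\beta\varphi=f .
\end{equation}
Consider the linear operator $(\theta,f)\mapsto(\nabla\varphi\circ X,\varphi|_K)$, from $C^{2,1/2}\times C^{1,1/2}$ to $C^{1,1/2}\times C(K)$. As a function of $(X,\beta)$, it has a bounded holomorphic extension to a complex ball of $C^{2,1/2}$ centred at $(X_*,0)$.
\end{lemma}

\begin{proof}
Extend $(X-X_*)\circ X_*^{-1}$ from the surface so that it is constant along the normals, and extend $\beta\,\mathbf e_z$ from the bottom so that it is constant along the verticals. Multiply these fields by cut-off functions supported in thin disjoint collars that avoid $K$, and add the identity. We get a map $\Theta$ which is affine in $(X,\beta)$ and is the identity on $K$. For real $(X,\beta)$ near $(X_*,0)$, it is a diffeomorphism from $\overline{\mathcal F_*}$ onto $\overline{\mathcal F(X,\beta)}$.

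Written for $\varphi\circ\Theta$, problem \eqref{bvp} is set in $\mathcal F_*$, with coefficients that are rational in $\nabla\Theta$, $\nabla^2\Theta$ and $\nabla\beta$. It defines an operator
$$C^{2,1/2}(\overline{\mathcal F_*})\to C^{0,1/2}(\overline{\mathcal F_*})\times C^{2,1/2}(\T^d)\times C^{1,1/2}(\T^d)$$
that depends holomorphically on $(X,\beta)$. This operator is invertible at $(X_*,0)$ by Schauder theory \cite[Chap.~6]{GT}, the Dirichlet and Neumann conditions being set on disjoint components of the boundary. Hence its inverse is holomorphic and bounded nearby. We conclude with $\nabla\varphi\circ\Theta=(\nabla\Theta)^{-T}\nabla(\varphi\circ\Theta)$.
\end{proof}

We write $\mathcal N(X,\beta)\theta:=\nabla\varphi\circ X$, where $\varphi$ solves \eqref{bvp} with $f=0$. The next lemma asks for no analyticity of the bottom.

\begin{lemma}\label{le:analytic}
Let $\gamma_*(t)$, $t\in[0,T]$, be a family of surfaces, analytic in $(t,\alpha)$. There are $\sigma_0,r,C>0$ with the following property. If $\sigma\le\sigma_0$, $|\beta|_2\le r$, $X=\gamma_*(t)+\zeta$ and $X'=\gamma_*(t)+\zeta'$ with $\|\zeta\|_{\sigma,2},\|\zeta'\|_{\sigma,2}\le r$, then
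\begin{align*}
\|\mathcal N(X,\beta)\theta\|_{\sigma,1}&\le C\|\theta\|_{\sigma,2},\\
\|\mathcal N(X,\beta)\theta-\mathcal N(X',\beta)\theta\|_{\sigma,1}&\le C\|\zeta-\zeta'\|_{\sigma,2}\|\theta\|_{\sigma,2}.
\end{align*}
Moreover, $\mathcal N(X,\beta)\theta\in A^1_\sigma$ depends continuously on $(t,\zeta,\beta,\theta)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:holo} and compactness, there is $r>0$ such that $\mathcal N$ is holomorphic, bounded and Lipschitz on the complex ball of radius $4r$ centred at $(\gamma_*(t),0)$, uniformly in $t$. For $\tau\in\mathbf C^d$, write $f_\tau:=f(\cdot+\tau)$. Choose $\sigma_0$ so that $|\gamma_*(t)_\tau-\gamma_*(t)|_2\le r$ for $|\tau|\le2\sigma_0$. Then
$$U(\tau):=\mathcal N(X_\tau,\beta)\theta_\tau$$
is holomorphic on $\{|\operatorname{Re}\tau|<\sigma_0,\ |\operatorname{Im}\tau|<\sigma\}$, with values in $C^{1,1/2}$.

For real $\tau$, the pair $(X_\tau,\theta_\tau)$ is a reparametrization of $(X,\theta)$, so $U(\tau)=U(0)_\tau$. Thus $\partial_{\tau_j}U=\partial_{\alpha_j}U$ for real $\tau$, and for all $\tau$ by analytic continuation. These are the Cauchy--Riemann equations for $\alpha+iv\mapsto U(iv)(\alpha)$. This function is therefore the holomorphic extension of $\mathcal N(X,\beta)\theta$. All the assertions follow from the bounds on $\mathcal N$, applied with $\tau=iv$.
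\end{proof}

\subsection{Local flows}\label{sec:local}

\begin{defn}\label{de:local}
A \emph{local flow} on $[0,T]$ is a pair $(\gamma_*,\Phi)$ with the following properties. The surfaces $\gamma_*(t)$, whose images are denoted by $\Gamma_t$, are analytic in $(t,\alpha)$. The function $\Phi$ is analytic in $(t,y)$ near $\{(t,y):y\in\Gamma_t\}$ and harmonic in $y$. Finally, with $P:=-(\partial_t\Phi+\frac12|\nabla\Phi|^2+gz)$,
$$\partial_t\gamma_*=\nabla\Phi\circ\gamma_*,\qquad P=0\ \text{ on }\Gamma_t,\qquad\int_{\Gamma_t}\partial_n\Phi\dd S=0 .$$
We write $\psi_*:=\Phi\circ\gamma_*$.
\end{defn}

A local flow satisfies both free boundary conditions, but its potential need not extend down to the bottom.

Given a local flow, we fix a height $h$ above all the $\Gamma_t$. We set $D_\beta:=\{b+\beta<z<h\}$ and call $\{z=h\}$ the lid. We then fix $\rho>0$ so small that, for every $t$, the closed $2\rho$-neighbourhood $K_t$ of $\Gamma_t$ is a tubular neighbourhood contained in $D_0$, and that $\Phi$ is defined near $\{(t,y):y\in K_t\}$. We denote by $O_t$ the closed $\rho$-neighbourhood of $\Gamma_t$ and by $K$ the compact set $\bigcup_tK_t\subset D_0$.

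\subsection{Stability of local flows}

\begin{prop}\label{pr:stab}
Let $(\gamma_*,\Phi)$ be a local flow. There are $\sigma_0,r>0$ and, for each $\delta>0$, a number $\epsilon>0$ such that the following holds. Let $\beta\in C^\infty([0,T]\times\T^d)$ satisfy $\sup_t|\beta|_2\le r$. Let $\Psi(t)$ be harmonic in $D_{\beta(t)}$ and smooth up to the boundary, with $N_\beta\Psi=\partial_t\beta$, and let $\Psi$ be continuous on $[0,T]\times K$. Assume that
$$\mathfrak e(t):=\max_{O_t}|\Psi(t)-\Phi(t)|\quad\text{satisfies}\quad\|\mathfrak e\|_{L^2(0,T)}\le\epsilon .$$
Then \eqref{laplace}--\eqref{ww} has a unique solution on $[0,T]$ starting from $(\gamma_*,\psi_*)(0)$, and
$$\sup_t\big(\|\gamma-\gamma_*\|_{\sigma_0/2,2}+\|\psi-\psi_*\|_{\sigma_0/2,2}\big)\le\delta .$$
\end{prop}

\begin{proof}
In this proof $C$ depends only on the local flow.

\noindent{\bf Step 1: compositions.} Take $\sigma_0$ and $r\le1$ from Lemma~\ref{le:analytic}. We reduce them so that $K\subset D_\beta$ and so that $\gamma=\gamma_*(t)+\zeta$ is a surface contained in $O_t$ whenever $\|\zeta\|_{\sigma,2}\le r$. By Subsection~\ref{app:harm}, a function $f$ that is harmonic in $O_t$ extends holomorphically to a complex neighbourhood of $\Gamma_t$ of fixed size. On it, $f$ and its derivatives up to order five are bounded by $C\max_{O_t}|f|$. Reducing $\sigma_0$ and $r$ again, we get for $\sigma\le\sigma_0$ and $\gamma'=\gamma_*(t)+\zeta'$ of the same form
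\begin{equation}\label{compo}
\|f\circ\gamma\|_{\sigma,2}\le C\max_{O_t}|f|,\qquad\|f\circ\gamma-f\circ\gamma'\|_{\sigma,2}\le C\max_{O_t}|f|\,\|\zeta-\zeta'\|_{\sigma,2}.
\end{equation}
The same bounds hold with $\nabla f$ on the left. They apply to $\Phi$, to $\partial_t\Phi$ and to $E:=\Psi-\Phi$. Hence $P\circ\gamma$ is also a Lipschitz function of $\zeta$.

\noindent{\bf Step 2: change of unknowns.} Write $\gamma=\gamma_*+\zeta$ and $\psi=\Phi\circ\gamma+\theta$. Let $\varphi$ solve \eqref{laplace}. The function $\varphi-\Psi$ is harmonic in the fluid, satisfies $N_\beta(\varphi-\Psi)=0$, and has the trace $\theta-E\circ\gamma$. Therefore
$$\nabla\varphi\circ\gamma=\nabla\Phi\circ\gamma+U,\qquad U:=\nabla E\circ\gamma+\mathcal N(\gamma,\beta)(\theta-E\circ\gamma).$$
Using $\partial_t(\Phi\circ\gamma)=(\partial_t\Phi)\circ\gamma+(\nabla\Phi\circ\gamma)\cdot\partial_t\gamma$, we find that \eqref{ww} is equivalent to
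\begin{equation}\label{pert}
\partial_t\zeta=\nabla\Phi\circ\gamma-\nabla\Phi\circ\gamma_*+U,\qquad\partial_t\theta=P\circ\gamma+\tfrac12\,U\cdot U .
\end{equation}
The initial data are zero, and $P\circ\gamma_*=0$. Observe that only $U$ loses a derivative, and that neither $\partial_t\beta$ nor $\partial_tE$ appears.

\noindent{\bf Step 3: estimates.} Let $\mu\in(0,1]$, and set $Y:=(\zeta,\theta/\mu)$ and $\|Y\|_\sigma:=\|\zeta\|_{\sigma,2}+\mu^{-1}\|\theta\|_{\sigma,2}$. System \eqref{pert} reads $\partial_tY=F(t,Y)$. On the ball $\|Y\|_\sigma\le r$, Lemma~\ref{le:analytic} and \eqref{compo} give
$$\|U\|_{\sigma,1}\le C(\mu+\mathfrak e),\qquad\|U-U'\|_{\sigma,1}\le C(\mu+\mathfrak e)\|Y-Y'\|_\sigma .$$
At $Y=0$ we have $\|U\|_{\sigma_0,1}\le C\mathfrak e$. By \eqref{cauchy} and the inequalities $\mu+\mathfrak e\le(\mu+\mathfrak e)^2/\mu\le2(\mu+\mathfrak e^2/\mu)$, the map $F$ satisfies the hypotheses \eqref{hypCK} of Lemma~\ref{le:CK} with
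$$L=\frac C\mu,\qquad\ell=C\Big(\mu+\frac{\mathfrak e^2}\mu\Big),\qquad f=C\Big(\mathfrak e+\frac{\mathfrak e^2}\mu\Big).$$

We first fix $\mu$ so that $C\mu T\le\sigma_0/512$. This fixes $L$. For $\epsilon$ small we then have $\int\ell\le\sigma_0/256$, and $e^{8LT}\int f$ is as small as we wish. Lemma~\ref{le:CK} provides a solution with $\sup_t\|Y\|_{\sigma_0/2}$ arbitrarily small. The estimate on $\psi-\psi_*=\theta+\Phi\circ\gamma-\Phi\circ\gamma_*$ follows from \eqref{compo}. Uniqueness also follows from Lemma~\ref{le:CK}.
\end{proof}

\section{Controllability results}\label{sec:control}

\subsection{Main theorems}\label{sec:main}

\subsubsection{Statements}

A \emph{reference path} on an interval $I$ is a path of states $t\mapsto(X^\dagger,\psi^\dagger)(t)$, continuous for the $C^m$ topology, along which $\Vol(X^\dagger)$ is constant. It is not required to satisfy any equation.

\begin{theorem}\label{th:track}
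Let $T,\delta>0$, and let $(X^\dagger,\psi^\dagger)$ be a reference path on $[0,T]$ whose initial state is analytic. There exists $\beta\in C_c^\infty((0,T)\times\omega)$ such that \eqref{laplace}--\eqref{ww} has a unique solution on $[0,T]$ starting from $(X^\dagger,\psi^\dagger)(0)$, and such that, for all $t\in[0,T]$,
$$\|\beta(t)\|_{C^m}<\delta,\qquad\mathrm d_m\big((\gamma,\psi)(t),(X^\dagger,\psi^\dagger)(t)\big)<\delta .$$
\end{theorem}

\begin{theorem}\label{th:fine}
Let $(X^\dagger,\psi^\dagger)$ be any reference path on an open interval $I$, and let $\delta:I\to(0,\infty)$ be continuous. There exist $\beta\in C^\infty(I\times\T^d)$, with $\beta(t)$ supported in $\omega$, and a solution on $I$ such that, for all $t\in I$,
$$\|\beta(t)\|_{C^m}<\delta(t),\qquad\mathrm d_m\big((\gamma,\psi)(t),(X^\dagger,\psi^\dagger)(t)\big)<\delta(t).$$
The same holds for $I=[0,T)$, $T\le\infty$, if $(X^\dagger,\psi^\dagger)(0)$ is analytic. In that case $\beta$ vanishes near $t=0$, and $(\gamma,\psi)$ is the unique solution starting from this state.
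\end{theorem}

\begin{cor}[Global exact controllability]\label{cor:exact}
Let $T,\delta>0$. Let $(X_0,\psi_0)$ and $(X_1,\psi_1)$ be two states with the same volume, whose surfaces can be joined by a continuous path of surfaces. There exist a control
$$\beta\in C([0,T];C^m(\T^d))\cap C^\infty((0,T)\times\T^d),\qquad\beta(0)=\beta(T)=0,$$
with $\beta(t)$ supported in $\omega$ and $\|\beta(t)\|_{C^m}<\delta$, and a solution on $(0,T)$ such that
$$\lim_{t\to0}\mathrm d_m\big((\gamma,\psi)(t),(X_0,\psi_0)\big)=0,\qquad\lim_{t\to T}\mathrm d_m\big((\gamma,\psi)(t),(X_1,\psi_1)\big)=0 .$$
If $X_0,X_1$ are the graphs of $\eta_0,\eta_1$, the surface can be kept a graph. Then $(\eta,\psi)$ belongs to $C([0,T];C^m\times C^m/\R)$ and takes the values $(\eta_0,\psi_0)$ and $(\eta_1,\psi_1)$ at the end times. If $(X_0,\psi_0)$ is analytic, $\beta$ can be taken to vanish near $t=0$, and the solution is the unique one on $[0,T)$ starting from this state.
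\end{cor}

\subsubsection{Comments}

\begin{rem}
The surface and the potential are tracked independently of each other. A wave can thus be made to travel against the direction that its potential indicates, or to stand still with an overhanging crest. By Theorem~\ref{th:fine}, water initially at rest can be driven to a self-intersection or to a corner at any chosen time. The sign of $g$ plays no role, so a layer hanging from a ceiling can be brought back to equilibrium as well.
\end{rem}

\begin{rem}
The results have the following limits. The displacement of the bottom is small, but its velocity is large. In Corollary~\ref{cor:exact} we have no bound on this velocity, or on the kinetic energy, near the end times. We claim no uniqueness when the initial state is not analytic. Our flows need not satisfy the Rayleigh--Taylor sign condition, so their stability holds in analytic norms and is not claimed in Sobolev norms. Finally, the proof of Proposition~\ref{pr:stab} does not cover surface tension.
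\end{rem}

\subsubsection{Outline of the proof}

In Subsection~\ref{sec:surface} we approximate the reference path by a local flow. In Subsection~\ref{sec:runge} we approximate its potential by one that is produced by sources and sinks placed in $\omega$. In Subsection~\ref{sec:bottom} we replace these sources by a vibration of the impermeable bottom. Proposition~\ref{pr:stab} then gives Theorem~\ref{th:track}, and an iteration gives Theorem~\ref{th:fine}. The order of the choices matters: the local flow, and with it all the stability constants, is fixed before the sources are chosen.

\subsection{Moonwalking of the free surface}\label{sec:surface}

\begin{prop}\label{pr:surface}
Under the hypotheses of Theorem~\ref{th:track}, there is a local flow with $(\gamma_*,\psi_*)(0)=(X^\dagger,\psi^\dagger)(0)$, and there are diffeomorphisms $\kappa_t$ of $\T^d$, analytic in $(t,\alpha)$ with $\kappa_0=\mathrm{id}$, such that
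$$\|(\gamma_*\circ\kappa_t-X^\dagger,\ \psi_*\circ\kappa_t-\psi^\dagger)\|_m<\delta\qquad(0\le t\le T).$$
\end{prop}

\begin{proof}
{\bf Step 1: we may assume that the reference path is analytic in $(t,\alpha)$.} Approximate $(\tilde X^\dagger,\psi^\dagger)$ in $C([0,T];C^m)$ by polynomials in $t$ whose coefficients are trigonometric polynomials. Restore the initial value by adding an analytic function of $\alpha$. Then restore the volume by a vertical translation $c(t)\mathbf e_z$. The function $c$ is analytic and $c(0)=0$. Both corrections are small.

\noindent{\bf Step 2: reduction to a Hamilton--Jacobi equation.} Let $X(t)$ be a family of surfaces of constant volume, analytic in $(t,\alpha)$. Set $\mathfrak g_{ij}=\partial_iX\cdot\partial_jX$ and decompose $\partial_tX=Vn+W^i\partial_iX$, with summation on repeated indices. Define
$$H_X(t,\alpha,p):=\tfrac12\,\mathfrak g^{ij}p_ip_j-W^ip_i-\tfrac12V^2+gX_z .$$
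Suppose that $\psi$ is an analytic solution of
\begin{equation}\label{HJ}
\partial_t\psi+H_X(t,\alpha,\nabla\psi)=0 .
\end{equation}
The hypersurface $\{(t,X(t,\alpha))\}$ is not characteristic for $\Delta_y$. By the Cauchy--Kovalevskaya theorem, there is an analytic function $\Phi$ near it such that $\Delta_y\Phi=0$, $\Phi\circ X=\psi$ and $\partial_n\Phi\circ X=V$. Then
$$\nabla\Phi\circ X=\mathfrak g^{ij}\partial_j\psi\,\partial_iX+Vn,\qquad\partial_t\psi=(\partial_t\Phi)\circ X+W^i\partial_i\psi+V^2 .$$
Hence $-P\circ X=\partial_t\psi+H_X(t,\alpha,\nabla\psi)=0$. The flux of $\Phi$ is $\int V\dd S=0$.

Let $\kappa_t^{-1}$ be the flow on $\T^d$ of the vector field $\mathfrak g^{ij}\partial_j\psi-W^i$, and put $\gamma_*:=X\circ\kappa_t^{-1}$. Then $\partial_t\gamma_*=\nabla\Phi\circ\gamma_*$. So $(\gamma_*,\Phi)$ is a local flow, and $(\gamma_*,\psi_*)\circ\kappa_t=(X,\psi)$. It remains to find such a pair $(X,\psi)$ close to $(X^\dagger,\psi^\dagger)$, with the same initial value.

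\noindent{\bf Step 3: the oscillating surface.} Quantities related to $X^\dagger$ carry a dagger. Let
$$R:=\partial_t\psi^\dagger+H_{X^\dagger}(t,\alpha,\nabla\psi^\dagger),\qquad M>\max|R| .$$
For a large integer $k$, set
$$A(t,\alpha):=2\sqrt{R+M}\,e^{ik\alpha_1}-a_k(t),$$
where $a_k(t)\in\mathbf C$ is chosen so that $\int A\dd S^\dagger=0$. Integration by parts shows that $\max|a_k|=O(k^{-N})$ for every $N$. Consequently
\begin{equation}\label{Rk}
R_k:=R+M-\tfrac14|A|^2\longrightarrow0\quad\text{in }C([0,T];C^j)\text{ for every }j .
\end{equation}

For $\varepsilon>0$ define
$$X:=X^\dagger+\varepsilon\operatorname{Re}(Ae^{it/\varepsilon})\,n^\dagger-\varepsilon\big(\operatorname{Re}(A)\,n^\dagger\big)\big|_{t=0}+c(t)\,\mathbf e_z ,$$
where the analytic function $c$, with $c(0)=0$, is chosen to keep the volume constant. Below, $k$ is fixed, and $O(\varepsilon)$ is understood in $C([0,T];C^j)$ for every $j$. Put $w(t,\tau,\alpha):=\operatorname{Re}(iAe^{i\tau})$, to be evaluated at $\tau=t/\varepsilon$.

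Without the term $c$, the derivative of the volume would be $\int(V^\dagger+w)\dd S^\dagger+O(\varepsilon)=O(\varepsilon)$. Thus $c$ and $c'$ are $O(\varepsilon)$. It follows that
$$X=X^\dagger+O(\varepsilon),\qquad V=V^\dagger+w+O(\varepsilon),\qquad W=W^\dagger+O(\varepsilon).$$
In particular $X(t)$ is a surface for small $\varepsilon$, and
$$H_X=H_{X^\dagger}-V^\dagger w-\tfrac12w^2+O(\varepsilon),$$
where the error is a polynomial of degree two in $p$ with coefficients $O(\varepsilon)$.

\noindent{\bf Step 4: solution of \eqref{HJ}.} The mean of $V^\dagger w+\frac12w^2$ with respect to $\tau$ is $\frac14|A|^2$. Hence there is an analytic function $Z(t,\tau,\alpha)$, periodic in $\tau$, with
$$\partial_\tau Z=V^\dagger w+\tfrac12w^2-\tfrac14|A|^2,\qquad Z|_{\tau=0}=0 .$$
We look for $\psi=\psi^\dagger+Mt+\varepsilon Z(t,t/\varepsilon,\alpha)+u$. Equation \eqref{HJ} becomes
\begin{equation}\label{HJu}
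\partial_tu+\mathcal H'(t,\alpha,\nabla u)=0,\qquad u|_{t=0}=0 .
\end{equation}
Here $\mathcal H'$ is analytic, $\mathcal H'=\mathcal H+R_k+O(\varepsilon)$, and
$$\mathcal H(t,\alpha,p):=H_{X^\dagger}(t,\alpha,\nabla\psi^\dagger+p)-H_{X^\dagger}(t,\alpha,\nabla\psi^\dagger).$$
The function $\mathcal H$ does not depend on $k$ or $\varepsilon$, and it vanishes for $p=0$.

Consider the characteristics
$$\dot\chi=\partial_p\mathcal H',\qquad\dot p=-\partial_\alpha\mathcal H',\qquad(\chi,p)|_{t=0}=(\alpha,0).$$
With $\mathcal H$ in place of $\mathcal H'$, we have $p\equiv0$, and $\chi$ is the flow of a vector field on $\T^d$. By \eqref{Rk}, taking first $k$ large and then $\varepsilon$ small makes the coefficients of $\mathcal H'-\mathcal H$ arbitrarily small in $C([0,T];C^{m+2})$. By Gronwall's lemma, the characteristics of $\mathcal H'$ then exist on $[0,T]$ and are close to those of $\mathcal H$ in $C([0,T];C^m)$. So $\chi(t,\cdot)$ is an analytic diffeomorphism for all $t$. The method of characteristics gives an analytic solution of \eqref{HJu}, and $\nabla u=p\circ\chi^{-1}$ is arbitrarily small in $C([0,T];C^m)$.

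Thus $\|(X-X^\dagger,\psi-\psi^\dagger)\|_m<\delta$ on $[0,T]$, and the two pairs agree at $t=0$.
\end{proof}

\subsection{Sources and sinks on the bottom}\label{sec:runge}

In this subsection and the next, a local flow is fixed, and we use the notation of Subsection~\ref{sec:local}.

\begin{prop}\label{pr:runge}
For every $\epsilon>0$ there exist $Q\in C_c^\infty((0,T)\times\omega;\R^d)$ and $\Psi_0\in C^\infty([0,T]\times\overline{D_0})$, harmonic in $y$, such that
$$N_0\Psi_0=\Div Q,\qquad\int_0^T\max_{O_t}|\Psi_0-\Phi|^2\dd t<\epsilon^2 .$$
\end{prop}

\begin{proof}
Let $\mathcal R$ be the space of harmonic functions $f\in C^\infty(\overline{D_0})$ such that $N_0f=\Div q$ for some $q\in C_c^\infty(\omega;\R^d)$. Both $q$ and the trace of $f$ on the lid can be prescribed arbitrarily. We claim that, for fixed $t$, $\Phi(t)$ is a uniform limit on $K_t$ of elements of $\mathcal R$.

Let $\nu$ be a measure on $K_t$ that annihilates $\mathcal R$. Let $v\in L^1(D_0)$ solve $-\Delta v=\nu$, with $N_0v=0$ and with $v=0$ on the lid. It is smooth away from $K_t$, up to the boundary. For $f\in\mathcal R$, Green's formula gives
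$$0=\int f\dd\nu=-\int_{\T^d}(f\,\partial_zv)(x,h)\dd x-\int_\omega v(x,b(x))\Div q\dd x .$$
Hence $\partial_zv=0$ on the lid, and $v(x,b(x))$ equals a constant $c$ on $\omega$.

The set $D_0\setminus K_t$ has two connected components: $D^+$, which touches the lid, and $D^-$, which touches the bottom. By uniqueness in the Cauchy problem for the Laplace equation, $v=0$ in $D^+$ and $v=c$ in $D^-$. Let $\chi\in C^\infty_c(D_0)$ be equal to $1$ near $K_t$ and supported where $\Phi(t)$ is harmonic. Since $\Delta(\chi\Phi)$ vanishes near $K_t$,
$$\int\Phi\dd\nu=-\int_{D_0}v\,\Delta(\chi\Phi)=-c\int_{\mathcal F(\gamma_*(t),0)}\Delta(\chi\Phi)=-c\int_{\Gamma_t}\partial_n\Phi\dd S=0 .$$
The claim follows from the Hahn--Banach theorem.

Now let $\epsilon'>0$. If $f\in\mathcal R$ is $\epsilon'$-close to $\Phi(t_0)$ on $K_{t_0}$, then it is $2\epsilon'$-close to $\Phi(t)$ on $O_t$ for $t$ near $t_0$. A partition of unity in time gives a finite sum $\sum\chi_j(t)f_j$, with $f_j\in\mathcal R$, that is $2\epsilon'$-close to $\Phi(t)$ on $O_t$ for all $t$. We multiply it by a function in $C_c^\infty((0,T);[0,1])$ equal to $1$ outside a set of small measure. On this set the error is at most $\max|\Phi|+2\epsilon'$, so the result follows.
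\end{proof}

\subsection{Moonwalking of the bottom}\label{sec:bottom}

Let $\Psi_0$ and $Q$ be as in Proposition~\ref{pr:runge}. For a small control $\beta$, let $\Psi^\beta(t)$ be the harmonic function in $D_{\beta(t)}$ that equals $\Psi_0(t)$ on the lid and satisfies $N_\beta\Psi^\beta=\partial_t\beta$.

\begin{prop}\label{pr:bottom}
There is a sequence $\beta_k\in C_c^\infty((0,T)\times\omega)$ such that
$$\sup_t\|\beta_k(t)\|_{C^m}\to0,\qquad\max_{[0,T]\times K}|\Psi^{\beta_k}-\Psi_0|\to0 .$$
\end{prop}

\begin{proof}
{\bf Step 1: expansion with respect to the shape.} Let $S(\beta)f$ be the harmonic function in $D_\beta$ that vanishes on the lid and has Neumann data $N_\beta S(\beta)f=f$. Set
$$\mathcal Vf(x):=\big(\nabla_xS(0)f\big)(x,b(x)).$$
For smooth $\beta$ and $f$, put $u_s:=S(s\beta)f$. After the change of variables used in Lemma~\ref{le:holo}, $u_s$ is smooth in $(s,y)$ up to the boundary. So $\dot u:=\partial_su_s|_{s=0}$ is harmonic in $D_0$, smooth up to the boundary, and zero on the lid. We differentiate $N_{s\beta}u_s=f$ and use $\partial_z^2u_0=-\Delta_xu_0$. This gives, at $z=b$,
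$$N_0\dot u=\beta\,(\Delta_xu_0+\nabla b\cdot\nabla_x\partial_zu_0)+\nabla\beta\cdot\nabla_xu_0=\Div(\beta\,\mathcal Vf).$$
Lemma~\ref{le:holo}, applied with the lid as the upper surface, bounds the Taylor remainder. It also shows that the contribution of the data on the lid changes by $O(|\beta|_2)$. Therefore, uniformly on $[0,T]\times K$,
\begin{equation}\label{expansion}
\Psi^\beta-\Psi_0=S(0)\big[\partial_t\beta+\Div(\beta\,\mathcal V\partial_t\beta-Q)\big]+O\big(|\beta|_2+|\beta|_2^2\,|\partial_t\beta|_1\big).
\end{equation}
Since $K$ is at a positive distance from the bottom, $S(0)$ has a smooth kernel there. It is thus bounded from $H^{-N}(\T^d)$ to $C(K)$ for every $N$.

\noindent{\bf Step 2: the operator $\mathcal V$.} Let $\Lambda$ be the Dirichlet-to-Neumann operator of the bottom and $\lambda(x,\xi)$ its principal symbol, as in Subsection~\ref{app:DN}. The trace of $u=S(0)f$ on the bottom is $-\Lambda^{-1}f$. The gradient of this trace is $\mathcal Vf+\partial_zu\,\nabla b$, and $\partial_zu=f+\nabla b\cdot\mathcal Vf$. Hence
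\begin{equation}\label{V}
\mathcal Vf=-J^{-1}\big(\nabla\Lambda^{-1}f+f\,\nabla b\big),\qquad J:=\mathrm{Id}+\nabla b\otimes\nabla b .
\end{equation}

\noindent{\bf Step 3: choice of the vibration.} Let $\Xi:=\{\mathbf e_j,-2\mathbf e_j:1\le j\le d\}$. Take $A_0\in C_c^\infty((0,T)\times\omega)$ equal to $1$ on the support of $Q$, and set
$$q_j:=-2\lambda(x,\mathbf e_j)\,(JQ)_j,\qquad A_{\mathbf e_j}:=\tfrac12(A_0+q_j),\qquad A_{-2\mathbf e_j}:=\tfrac12(A_0-q_j).$$
Then $A_{\mathbf e_j}^2-A_{-2\mathbf e_j}^2=q_j$. For a large integer $k$, put $a:=k^{-m-9}$ and
$$\beta_k:=a\sum_{\xi\in\Xi}A_\xi\cos\vartheta_\xi,\qquad\vartheta_\xi:=k\,\xi\cdot x-t/a^2 .$$
Each term runs around a circle of radius $a$, at frequency $a^{-2}$, in a plane of shapes. This is the usual way of producing a Lie bracket. We have
$$\partial_t\beta_k=a^{-1}\sum_\xi A_\xi\sin\vartheta_\xi+a\sum_\xi\partial_tA_\xi\cos\vartheta_\xi .$$
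Uniformly in $t$,
$$\|\beta_k\|_{C^m}=O(ak^m),\qquad|\beta_k|_2^2\,|\partial_t\beta_k|_1=O(ak^8),\qquad\|\partial_t\beta_k\|_{H^{-N}}=O(a^{-1}k^{-N}).$$
These quantities tend to zero if $N>m+9$. By \eqref{expansion}, it remains to prove that $\beta_k\mathcal V\partial_t\beta_k\to Q$ in $H^{-1}$, uniformly in $t$.

\noindent{\bf Step 4: the quadratic term.} By \eqref{V} and \eqref{symbol}, we have in the uniform norm
$$\beta_k\mathcal V\partial_t\beta_k=-J^{-1}\sum_{\xi,\xi'\in\Xi}A_\xi A_{\xi'}\cos\vartheta_{\xi'}\Big(\frac{\xi}{\lambda(x,\xi)}\cos\vartheta_\xi+\nabla b\,\sin\vartheta_\xi\Big)+O(k^{-1}).$$
Expand the products into the phases $\vartheta_\xi\pm\vartheta_{\xi'}$. For $\xi,\xi'\in\Xi$ we always have $\xi+\xi'\ne0$. So every term oscillates in $x$ with a frequency at least $k$, and tends to zero in $H^{-1}$, except for the mean of $\cos^2\vartheta_\xi$. Since $\lambda$ is even and homogeneous of degree one in $\xi$, the limit is
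$$-\frac12J^{-1}\sum_{\xi\in\Xi}\frac{A_\xi^2\,\xi}{\lambda(x,\xi)}=-\frac12J^{-1}\sum_{j=1}^d\frac{q_j\,\mathbf e_j}{\lambda(x,\mathbf e_j)}=Q .\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{th:track}}

Apply Proposition~\ref{pr:surface} with $\delta/2$. This fixes a local flow and the diffeomorphisms $\kappa_t$. Let $\sigma_0$ and $r$ be given by Proposition~\ref{pr:stab} for this flow. Choose $\delta'>0$ so that
$$\|\zeta\|_{\sigma_0/2,2}+\|\theta\|_{\sigma_0/2,2}\le\delta'\quad\Longrightarrow\quad\|(\zeta\circ\kappa_t,\theta\circ\kappa_t)\|_m<\delta/2\ \text{ for all }t .$$
Let $\epsilon$ be the number that Proposition~\ref{pr:stab} associates with $\delta'$.

Proposition~\ref{pr:runge}, applied with $\epsilon/2$, gives $\Psi_0$ and $Q$. Proposition~\ref{pr:bottom} then gives $\beta=\beta_k$ with $\|\beta(t)\|_{C^m}<\delta$, $|\beta(t)|_2\le r$ and $|\Psi^\beta-\Psi_0|\le\epsilon/(2\sqrt T)$ on $[0,T]\times K$. The function $\Psi^\beta$ is continuous on $[0,T]\times K$ by Lemma~\ref{le:holo}. So Proposition~\ref{pr:stab} applies with $\Psi=\Psi^\beta$. The solution that it provides satisfies
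$$\|(\gamma\circ\kappa_t-X^\dagger,\ \psi\circ\kappa_t-\psi^\dagger)\|_m<\delta\qquad(0\le t\le T).\eqno\qed$$

\subsection{Proof of Theorem~\ref{th:fine} and of Corollary~\ref{cor:exact}}

\begin{proof}[Proof of Theorem~\ref{th:fine}]
Write $s^\dagger:=(X^\dagger,\psi^\dagger)$ and let $V_0$ be its volume. Let $t_0<t_1<\cdots$ be points of $I$ tending to its right end, with $t_0=0$ in the case $I=[0,T)$. Put $\bar\delta_n:=\min_{[t_n,t_{n+1}]}\delta$.

Given a state $s$ of volume $V_0$, consider on $[t_n,t_{n+1}]$ the path
\begin{equation}\label{patch}
s^\dagger(t)+\frac{t_{n+1}-t}{t_{n+1}-t_n}\big(s-s^\dagger(t_n)\big)+\big(c(t)\mathbf e_z,0\big),
\end{equation}
where $c$ makes the volume equal to $V_0$. Then $c(t_n)=c(t_{n+1})=0$, so this path joins $s$ to $s^\dagger(t_{n+1})$. Choose numbers $\delta_n>0$ so small that $\delta_{n+1}\le\bar\delta_n/2$, and that \eqref{patch} is a reference path staying within $\bar\delta_n/2$ of $s^\dagger$ whenever $\|s-s^\dagger(t_n)\|_m<\delta_n$.

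Let $s_0$ be an analytic state of volume $V_0$ with $\|s_0-s^\dagger(t_0)\|_m<\delta_0$. In the case $I=[0,T)$, take $s_0=s^\dagger(0)$. Assume that we have an analytic state $s_n$ of volume $V_0$ with $\|s_n-s^\dagger(t_n)\|_m<\delta_n$. Apply Theorem~\ref{th:track} on $[t_n,t_{n+1}]$ to the path \eqref{patch} with $s=s_n$, and with the tolerance $\delta_{n+1}$. The required bounds then hold on this interval. The final state is analytic, and it has volume $V_0$ because $\beta(t_{n+1})=0$. After an analytic change of labels, it is a state $s_{n+1}$ with $\|s_{n+1}-s^\dagger(t_{n+1})\|_m<\delta_{n+1}$. So the induction goes on.

We undo the changes of labels and put the pieces together. The control vanishes near each $t_n$, so it is smooth. The equations show that the time derivatives of $(\gamma,\psi)$ match at $t_n$. We obtain a solution to the right of $t_0$, and it is unique by Theorem~\ref{th:track}. If $I$ is open, time reversal gives the same construction to the left of $t_0$. We only have to choose $s_0$ close enough to $s^\dagger(t_0)$ for both directions.
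\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
Let $X(t)$, $t\in[0,T]$, be a continuous path of surfaces from $X_0$ to $X_1$. The map $(x,z)\mapsto(x,b(x)+l(z-b(x)))$, $l>0$, sends surfaces to surfaces and multiplies the volume by $l$. Applying it with $l=\Vol(X_0)/\Vol(X(t))$, we get a path $X^\dagger$ of constant volume with the same ends. For graphs we simply take the linear interpolation. Let $\psi^\dagger$ interpolate linearly between $\psi_0$ and $\psi_1$.

Apply Theorem~\ref{th:fine} on $(0,T)$ with the tolerance $\delta'\,t(T-t)/T^2$, where $\delta'\le\delta$. If the initial state is analytic, apply it on $[0,T)$ with $\delta'(T-t)/T$. This gives the control and the two limits.

In the case of graphs, let $\gamma\circ\kappa=(Y_h,Y_z)$ be a parametrization for which the deviation is less than the tolerance. For $\delta'$ small, $Y_h$ is a diffeomorphism. The surface is then the graph of $\eta=Y_z\circ Y_h^{-1}$, and the potential on it is $\psi\circ\kappa\circ Y_h^{-1}$. At the end times, $Y_h$ tends to the identity in $C^m$. The last assertions follow from the continuity of composition and inversion in $C^m$.
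\end{proof}

\appendix

\section{Two classical facts}\label{app:classical}

\subsection{Complex extension of harmonic functions}\label{app:harm}

There are constants $c,C>0$, depending only on the dimension, with the following property. A bounded harmonic function $f$ on a real ball of radius $\rho$ extends holomorphically to the concentric complex ball of radius $c\rho$, where it is bounded by $C\sup|f|$. This follows by summing the Taylor series with the interior estimates of \cite[Theorem~2.10]{GT}. Two such extensions agree where both are defined, because the intersection of two complex balls with real centres is convex and, if nonempty, meets the real space.

\subsection{The Dirichlet-to-Neumann operator of the bottom}\label{app:DN}

For $u$ harmonic in $D_0$ and zero on the lid, set $\Lambda\big(u(\cdot,b(\cdot))\big):=-N_0u$. Then $\Lambda$ is an invertible, elliptic, classical pseudodifferential operator of order one on $\T^d$, with principal symbol
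$$\lambda(x,\xi)=\big((1+|\nabla b|^2)|\xi|^2-(\nabla b\cdot\xi)^2\big)^{1/2}.$$
See \cite[Chap.~7, \S11]{Ta} and \cite[Chap.~3]{La}. Hence $\nabla\Lambda^{-1}$ is a classical operator of order zero with principal symbol $i\xi/\lambda(x,\xi)$. For $\xi\in\mathbf Z^d\setminus\{0\}$ and integers $k\to+\infty$, the expansion of such an operator on oscillating functions gives
\begin{equation}\label{symbol}
\nabla\Lambda^{-1}\big(Ae^{ik\xi\cdot x}\big)=\frac{i\xi}{\lambda(x,\xi)}\,Ae^{ik\xi\cdot x}+O(k^{-1}).
\end{equation}
This holds in the uniform norm, uniformly for $A$ in a bounded subset of $C^\infty(\T^d)$. For a flat bottom, $\Lambda$ is the Fourier multiplier $|\xi|\coth((h-b)|\xi|)$.

\section{A Cauchy--Kovalevskaya lemma}\label{app:CK}

The following is a variant of Nishida's theorem \cite{Ni}. Its point is that the constant $L$ may be large without restricting the time of existence. Let $(\mathcal Y_\sigma)_{0<\sigma\le\sigma_0}$ be Banach spaces with $\mathcal Y_{\sigma'}\subset\mathcal Y_\sigma$ and $\|\cdot\|_\sigma\le\|\cdot\|_{\sigma'}$ for $\sigma<\sigma'$.

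\begin{lemma}\label{le:CK}
Let $r,L>0$, and let $\ell,f\ge0$ be continuous on $[0,T]$. Assume that, for all $\sigma<\sigma'\le\sigma_0$, the map $F$ is continuous from $[0,T]\times\{\|Y\|_{\sigma'}\le r\}$ to $\mathcal Y_\sigma$, and satisfies there
\begin{equation}\label{hypCK}
\begin{aligned}
\|F(t,Y)-F(t,Y')\|_\sigma&\le L\|Y-Y'\|_\sigma+\frac{\ell(t)}{\sigma'-\sigma}\|Y-Y'\|_{\sigma'},\\
\|F(t,0)\|_\sigma&\le\frac{f(t)}{\sigma_0-\sigma}.
\end{aligned}
\end{equation}
Assume also that
$$\int_0^T\ell\le\frac{\sigma_0}{256},\qquad r_0:=\frac{16\,e^{8LT}}{\sigma_0}\int_0^Tf<r .$$
Then the problem $\partial_tY=F(t,Y)$, $Y(0)=0$, has a solution in $C^1([0,T];\mathcal Y_{\sigma_0/2})$ with $\sup_t\|Y\|_{\sigma_0/2}\le r_0$. Any solution that is continuous with values in some $\mathcal Y_\sigma$ coincides with it.
\end{lemma}

\begin{proof}
Set $\sigma_n:=\sigma_0(3+2^{-n})/4$ and
$$w_n(t,\sigma):=\sigma_n-\sigma-32\int_0^t\ell,\qquad\mathcal D_n:=\{(t,\sigma):0\le t\le T,\ \sigma>0,\ w_n(t,\sigma)>0\}.$$
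Let $Y_0=0$ and $Y_{n+1}(t)=\int_0^tF(s,Y_n(s))\dd s$. Put
$$M_n:=\sup_{\mathcal D_n}e^{-8Lt}\,w_n(t,\sigma)\,\|Y_{n+1}(t)-Y_n(t)\|_\sigma .$$
Then $M_0\le\int_0^Tf$. Suppose that $Y_{n+1}$ is defined on $\mathcal D_n$ and that $M_j\le4^{-j}M_0$ for $j\le n$. On $\mathcal D_{n+1}$ we have $w_j\ge\sigma_j-\sigma_{j+1}=2^{-j-3}\sigma_0$ for $j\le n$. Hence
\begin{equation}\label{sum}
\sum_{j\le n}\|Y_{j+1}(t)-Y_j(t)\|_\sigma\le\frac{8\,e^{8LT}M_0}{\sigma_0}\sum_{j\le n}2^{-j}\le r_0 .
\end{equation}
So $Y_n$ and $Y_{n+1}$ lie in the ball of radius $r$ on $\mathcal D_{n+1}$, and $Y_{n+2}$ is defined there.

Fix $(t,\sigma)\in\mathcal D_{n+1}$ and write $w(s):=w_{n+1}(s,\sigma)$. For $s\le t$, apply \eqref{hypCK} with $\sigma'=\sigma+w(s)/2$, noting that $w_n(s,\sigma')\ge w_{n+1}(s,\sigma')=w(s)/2$. Since $w'=-32\ell$, we get
$$\|Y_{n+2}(t)-Y_{n+1}(t)\|_\sigma\le M_n\int_0^te^{8Ls}\Big(\frac L{w(s)}+\frac{4\ell(s)}{w(s)^2}\Big)\dd s\le\frac{M_n\,e^{8Lt}}{4\,w(t)} .$$
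Thus $M_{n+1}\le M_n/4$, which completes the induction. Every $\mathcal D_n$ contains $[0,T]\times\{5\sigma_0/8\}$. By \eqref{sum}, the sequence $Y_n$ converges in $C([0,T];\mathcal Y_{5\sigma_0/8})$, and its limit is the required solution.

Let $Y'$ be another solution, continuous with values in $\mathcal Y_{\bar\sigma}$, where $\bar\sigma\le\sigma_0/2$. Suppose that $Y'(t_1)=Y(t_1)$. Since $r_0<r$, both solutions stay in the ball of radius $r$ for a short time after $t_1$. On this interval, the computation above, with the weight $w=\bar\sigma-\sigma-32\int_{t_1}^t\ell$, shows that the finite number $M:=\sup e^{-8Lt}w\,\|Y-Y'\|_\sigma$ satisfies $M\le M/4$. So $Y'=Y$ for a short time after $t_1$, and then on $[0,T]$ by continuation.
\end{proof}

\end{document}
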